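\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}^2}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\arcsinh}{arcsinh}

\begin{document}

\title{Hyperbolic surfaces where simple geodesics are exponentially dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

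\begin{abstract}
In every large genus $g$, we construct a closed hyperbolic surface in which each point lies within distance $e^{-cg}$ of a simple closed geodesic. We also prove that every closed hyperbolic surface of genus $g$ has a point at distance at least $e^{-Cg}$ from all simple geodesics. This determines how dense the Birman--Series set can be, up to the constant in the exponent.
\end{abstract}

\maketitle

\section{Introduction}

The closed geodesics on a closed hyperbolic surface $X$ are dense in it, but the simple ones are not. Call a complete geodesic \emph{simple} if it has no transverse self-intersection, and let $\BS(X)$ be the union of all such geodesics. Birman and Series proved that $\BS(X)$ is nowhere dense and has Hausdorff dimension one \cite{BirmanSeries}. The size of the largest hole in this set is measured by
\[
\gap(X)=\sup_{x\in X} d(x,\BS(X)).
\]
We write $r_g$ for the infimum of $\gap(X)$ over all closed, connected, oriented hyperbolic surfaces of genus $g$.

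Buser and Parlier made the Birman--Series theorem effective and showed that $r_g>0$ \cite{BPsparse}. Their explicit radius is exponentially small in $g^2$ when the systole is bounded below. In the other direction, they recently proved that the midpoint of a long simple geodesic arc is close to $\BS(X)$ \cite{BPfinding}. Every arc shorter than the systole is simple, so the congruence surfaces of systole about $\frac43\log g$ from \cite{BuserSarnak,KSV} give $r_g=O(g^{-2/3})$ along a sequence of genera \cite[Corollary 4.1 and Remark 4.2]{BPfinding}. As far as we know, no better bounds were available on either side. In particular, it was not known whether $r_g$ decays faster than a power of $g$. Large systole alone cannot decide this, because the systole is at most $2\log g+O(1)$.

We show that the true rate of decay is exponential.

\begin{thm}\label{thm:dense}
There is a constant $c>0$ such that for every sufficiently large $g$, there exists a closed hyperbolic surface of genus $g$ in which every point is within distance $e^{-cg}$ of a simple closed geodesic.
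\end{thm}

\begin{thm}\label{thm:gap}
There is a constant $C>0$ such that every closed hyperbolic surface $X$ of genus $g\geq 2$ satisfies $\gap(X)\geq e^{-Cg}$.
\end{thm}

Thus $\log(1/r_g)$ is comparable to $g$ for large $g$. Note that Theorem~\ref{thm:gap} makes no assumption on the systole.

The surfaces in Theorem~\ref{thm:dense} come from the two-step construction that Fortier Bourque used to find small filling sets of systoles \cite{FB}. Right-angled polygons are first assembled into a block along a map of large girth, and blocks are then glued along a graph of large girth. The geometry of the tiles never changes, while the systole becomes as large as we please. In \cite{FB} the gluing graph is very symmetric, which forces prescribed geodesics to close up. We want geodesics to avoid themselves for as long as possible, so we take a random cover of that graph instead.

Besides its large systole, we use one property of the resulting surface. Say that $X$ is \emph{$(\lambda,\eps)$-expanding} if
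\[
\int_X|\nabla f|^2\geq\lambda\int_X f^2
\]
for every Lipschitz function $f$ such that $\area\{f\neq0\}\leq\eps\area(X)$. The construction gives this with $\lambda$ independent of the systole, which is what the following criterion needs.

\begin{thm}\label{thm:criterion}
For every $\lambda\in(0,1/4]$ there is an $s>0$ with the following property. For every $\eps\in(0,1/2]$ there is a $c>0$ such that if $X$ is $(\lambda,\eps)$-expanding, has systole at least $s$ and has sufficiently large genus $g$, then every point of $X$ is within distance $e^{-cg}$ of a simple closed geodesic.
\end{thm}

A surface with first positive Laplace eigenvalue $\lambda_1$ is $(\lambda_1/2,1/2)$-expanding, by the Cauchy--Schwarz inequality. Hence the largest gap is $e^{-\Theta(g)}$ along any sequence of surfaces with a uniform spectral gap and systole tending to infinity. This includes the congruence surfaces used in \cite{BPfinding}.

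To prove Theorem~\ref{thm:criterion}, we find a geodesic through any given point that stays away from itself for a time proportional to $g$. The difficulty is that a single angle controls both ends of the geodesic. We choose this angle through nested intervals, as in Schmidt's game \cite{Schmidt}, and keep both ends out of dead ends by means of a potential function. This part is in the spirit of the greedy embeddings into expanders of Friedman and Pippenger \cite{FP}.

\subsection*{Organization}
We recall the blocks in Section~\ref{sec:blocks} and glue them in Section~\ref{sec:gluing}. The potential is defined in Section~\ref{sec:obstacles} and is used to steer a geodesic in Section~\ref{sec:steering}. In Section~\ref{sec:closing} we turn that geodesic into a simple closed one, which proves Theorems~\ref{thm:criterion} and~\ref{thm:dense}. Section~\ref{sec:gaps} is independent of the others. It contains the proof of Theorem~\ref{thm:gap}, followed by some questions.

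Throughout, $C$ denotes an absolute constant whose value may change from line to line, and $A(r)=2\pi(\cosh r-1)$ is the area of a disk of radius $r$ in $\HH$.

\section{Building blocks}\label{sec:blocks}

Let $p\geq 8$ be a power of $2$. By a theorem of Evans \cite{Evans} (see \cite[Theorem 2.1]{FB}), there is a finite connected graph $M$ of valence $4$ and girth $p$, embedded in a closed oriented surface so that each face is an embedded closed disk with $p$ sides. Let $d\geq4$ be the number of faces.

Let $P$ be the regular right-angled hyperbolic octagon, with sides colored alternately red and blue. It has area $2\pi$, and its side length $\ell_0$ is larger than $1$. Take one copy of $P$ for each vertex of $M$, and glue blue sides in pairs according to the edges of $M$, respecting the cyclic order at each vertex. The result is the \emph{block} $B$, and the copies of $P$ are its \emph{tiles}. The block has $d$ geodesic boundary components, one for each face of $M$, all of length $p\ell_0$. The four red sides of a tile lie on four different boundary components.

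By a \emph{passage} through a surface with geodesic boundary, we mean a geodesic arc that meets the boundary transversely and exactly at its endpoints. We quote the following from \cite[Lemma 2.3, Corollary 2.4 and Lemma 2.5]{FB}.

\begin{lem}[Fortier Bourque]\label{lem:block}
In the block $B$,
\begin{enumerate}[(i)]
\item every closed geodesic has length at least $p\ell_0$;
\item every passage from a boundary component to itself has length at least $p\ell_0/2$;
\item every passage has length at least $\ell_0$.
\end{enumerate}
\end{lem}

In order to reach every genus, we also use the pair of pants $Y$ whose three boundary components have length $p\ell_0$. Statement (i) holds in $Y$, since a shortest closed geodesic in $Y$ is simple and is therefore a boundary component. Statement (ii) follows by closing up a passage along the shorter of the two boundary arcs between its endpoints.

\section{Gluing graphs}\label{sec:gluing}

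\subsection*{Sparse covers}
There is a finite connected graph $G_0$ of valence $d$ and girth $p$ that covers the graph with two vertices joined by $d$ edges \cite{ArchPerkel,SeressSwartz} (see \cite[Theorem 3.2]{FB}). Every cover of $G_0$ is thus bipartite, has girth at least $p$, and has a proper coloring of its edges by the boundary components of $B$. The next lemma is a standard first moment computation, of a kind that goes back to Erd\H os.

\begin{lem}\label{lem:sparse}
There is an $\eta>0$ such that for every large $k$, the graph $G_0$ has a connected cover $G$ of degree $k$ in which every set $U$ of at most $\eta k$ vertices spans at most $\frac54|U|$ edges.
\end{lem}

\begin{proof}
Let $n_0=|V(G_0)|$. Over each edge of $G_0$, choose a uniformly random matching between the two fibers. Fix a set $U$ of size $u\leq k/2$ and reveal the edges incident to it one at a time. There are at most $du$ of them, and each has its other endpoint in $U$ with conditional probability at most $u/(k-u)\leq 2u/k$. So the probability that some set of size $u$ spans more than $5u/4$ edges is at most
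\[
\Big(\frac{en_0k}{u}\Big)^u\,2^{du}\Big(\frac{2u}{k}\Big)^{5u/4}=\Big(K\Big(\frac uk\Big)^{1/4}\Big)^u,
\]
where $K$ depends only on $G_0$. If $K\eta^{1/4}\leq1/2$, then the sum of these terms over $1\leq u\leq\eta k$ tends to zero as $k\to\infty$.

A disconnected cover contains a cover of degree $j\leq k/2$. The expected number of these is $\sum_{1\leq j\leq k/2}\binom kj^{n_0-dn_0/2}$, which also tends to zero because $dn_0/2-n_0\geq 2$.
\end{proof}

\subsection*{Gluing}
Set $\Lambda=|V(G_0)|\,|V(M)|$, which is even. Given a large $g$, write
\[
2g-2=k\Lambda+2j\qquad\text{with } 0\leq 2j<\Lambda,
\]
and let $G$ be a cover of degree $k$ as in Lemma~\ref{lem:sparse}. Fix a spanning tree of $G$. Among the edges outside this tree, choose $3j$ that are pairwise at distance at least $p$, and call them the \emph{cut edges}. This is possible for large $g$ since $j$ and $d$ are bounded.

Take a copy of $B$ for each vertex of $G$, oriented according to the side of the bipartition that contains the vertex. For each edge that is not cut, glue the two corresponding blocks by the identity along the boundary component given by the color of the edge. This leaves $6j$ boundary curves. Group them into triples and attach a copy of $Y$ to each triple, compatibly with orientations. We get a closed connected oriented hyperbolic surface $X$ of area $2\pi(k\Lambda+2j)$, hence of genus $g$.

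\begin{prop}\label{prop:systole}
The systole of $X$ is at least $p/2$.
\end{prop}

\begin{proof}
A closed geodesic contained in a block or in a pair of pants has length at least $p\ell_0$. Any other one is a concatenation of passages, and traces a closed walk in the graph $G'$ dual to the decomposition into blocks and pants. If the walk backtracks, then one of the passages has length at least $p\ell_0/2$.

Otherwise, the walk contains an embedded cycle of $G'$. Either this is a cycle of $G$, or it contains a path in $G$ that avoids the cut edges and joins two different ends of cut edges. In both cases it visits at least $p$ blocks, so the geodesic has length at least $p\ell_0$ by Lemma~\ref{lem:block}(iii).
\end{proof}

\begin{prop}\label{prop:expanding}
There is an absolute constant $\lambda\in(0,1/4]$ such that $X$ is $(\lambda,\eps)$-expanding for $\eps=\eta/(4\Lambda)$.
\end{prop}

\begin{proof}
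Let $H$ be the graph whose vertices are the tiles of $X$, with an edge for each red side shared by two tiles. Blocks are glued by the identity, so $H$ is a disjoint union of subgraphs of $G$, one for each vertex of $M$. A block meets at most one cut edge, so the vertices of $H$ have valence $3$ or $4$. By Lemma~\ref{lem:sparse}, a set $U'$ of at most $\eta k$ tiles has at least
\begin{equation}\label{eq:boundary}
3|U'|-2\cdot\tfrac54|U'|=\tfrac12|U'|
\end{equation}
edges of $H$ leaving it.

Let $f$ be Lipschitz with $\area\{f\neq0\}\leq\eps\area(X)$. For a tile $\tau$, let $f_\tau$ be the mean of $f$ on $\tau$ and let $E_\tau=\int_\tau|\nabla f|^2$. The Poincar\'e and trace inequalities on $P$ give
\begin{equation}\label{eq:poincare}
\int_\tau(f-f_\tau)^2+\int_{\partial\tau}(f-f_\tau)^2\leq CE_\tau .
\end{equation}
Hence $(f_\tau-f_{\tau'})^2\leq C(E_\tau+E_{\tau'})$ for adjacent tiles, and $f_\tau^2\leq CE_\tau$ whenever $f$ vanishes on at least half of $\tau$. Let $U$ be the set of the remaining tiles. Then $|U|\leq\eps\area(X)/\pi\leq\eta k$.

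Put $F(\tau)=|f_\tau|$ on $U$ and $F(\tau)=0$ elsewhere. Applying \eqref{eq:boundary} to the superlevel sets of $F^2$, and then the Cauchy--Schwarz inequality, we get
\[
\sum_\tau F(\tau)^2\leq2\sum_{\tau\sim\tau'}\big|F(\tau)^2-F(\tau')^2\big|
\leq2\Big(\sum_{\tau\sim\tau'}(F(\tau)-F(\tau'))^2\Big)^{\frac12}\Big(8\sum_\tau F(\tau)^2\Big)^{\frac12}.
\]
It follows that $\sum_\tau f_\tau^2\leq C\int_X|\nabla f|^2$. By \eqref{eq:poincare}, the integrals of $f^2$ over the blocks and over their boundaries satisfy the same bound.

It remains to treat the pants. Disks of radius $2$ embed in $X$ and have area larger than $2\pi$, so every point in a copy of $Y$ is within distance $2$ of its boundary. Integrating along shortest segments to the boundary in Fermi coordinates gives $\int_Yf^2\leq C\int_{\partial Y}f^2+C\int_Y|\nabla f|^2$. Since $\partial Y$ is glued to blocks, we conclude that $\int_Xf^2\leq C\int_X|\nabla f|^2$.
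\end{proof}

\section{Obstacles}\label{sec:obstacles}

In this section and the next, $X$ is any $(\lambda,\eps)$-expanding surface with $\lambda\leq1/4$ and $\eps\leq1/2$. We fix a step length $T$, which is large in terms of $\lambda$ only, and assume that $\sys(X)\geq2T+10$.

Let $\calN\subset X$ be a maximal set of points at pairwise distance at least $1$. Define a symmetric matrix $Q$ indexed by $\calN$ by
\[
Q(v,w)=\begin{cases}1000\,e^{-T}&\text{if }d(v,w)\leq T+3,\\0&\text{otherwise.}\end{cases}
\]
For $Z\subset\calN$, let $Q_Z$ be the submatrix with rows and columns in $Z$. We use the $\ell^2$ norm on $\R^\calN$ and set
\[
\sigma=\eps\area(X)/A(2T+8).
\]

\begin{lem}\label{lem:contraction}
If $T$ is large enough in terms of $\lambda$, then $\|Qf\|\leq\frac12\|f\|$ for every $f\in\R^\calN$ supported on at most $\sigma$ points.
\end{lem}

\begin{proof}
Let $Z$ be the set of points of $\calN$ within distance $T+3$ of the support of $f$. It is enough to show that $\|Q_Z\|\leq1/2$. Choose an open set $\Omega$ with smooth boundary that contains the closed $(T+4)$-neighborhood of $Z$ and lies in the $(2T+8)$-neighborhood of the support of $f$. Its area is at most $\eps\area(X)$, so its first Dirichlet eigenvalue is at least $\lambda$. The solution of $\Delta\psi+\frac\lambda2\psi=0$ in $\Omega$ with boundary value $1$ therefore exists and is positive.

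Let $\varphi$ be the radial solution of the same equation on $\HH$ with $\varphi(0)=1$. Since $0<\lambda/2<1/4$, it is positive and tends to zero at infinity. By the mean value property, the integral of $\psi$ over an embedded disk of radius $t$ in $\Omega$ is $b(t)$ times its value at the center, where $b(t)=2\pi\int_0^t\varphi(r)\sinh r\,dr=o(e^t)$. The open disks of radius $1/2$ centered on $\calN$ are disjoint, so for $v\in Z$ we have
\[
b(1/2)\sum_{w\in Z,\ d(v,w)\leq T+3}\psi(w)\leq b(T+4)\,\psi(v).
\]
The Schur test gives $\|Q_Z\|\leq1000\,e^{-T}b(T+4)/b(1/2)$, which tends to zero as $T\to\infty$.
\end{proof}

We now attach a potential to every small set of obstacles. Its useful feature is that a distant new obstacle changes it very little, no matter how the old obstacles are arranged.

\begin{lem}\label{lem:potential}
To each $S\subset\calN$ with $5|S|\leq\sigma$ one can associate a function $u_S\geq0$ on $\calN$ such that $u_\varnothing=0$ and
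\begin{enumerate}[(i)]
\item $u_S\geq1$ on $S$;
\item $Qu_S\leq u_S+\frac12$ everywhere;
\item if $5|S\cup S'|\leq\sigma$ and $d(v,S')\geq n(T+3)$ for an integer $n\geq 0$, then
\[u_{S\cup S'}(v)\leq u_S(v)+2^{1-n}|S'|^{1/2}.\]
\end{enumerate}
\end{lem}

\begin{proof}
Set $u_0=0$ and $u_{i+1}=\one_S+(Qu_i-\frac12)_+$. This sequence is non-decreasing in $i$ and in $S$. We claim that $\|u_i\|\leq2|S|^{1/2}$ and that $u_i$ is supported on at most $5|S|$ points. If this holds for $i$, then $\|Qu_i\|\leq|S|^{1/2}$ by Lemma~\ref{lem:contraction}. Hence $Qu_i$ exceeds $1/2$ at no more than $4|S|$ points, and the claim holds for $i+1$. The limit $u_S$ is supported on at most $5|S|$ points and satisfies $u_S=\one_S+(Qu_S-\frac12)_+$. This gives (i) and (ii).

For (iii), let $Z$ be the support of $u_{S\cup S'}$ and let $f=u_{S\cup S'}-u_S\geq0$. Then $f$ is supported on $Z$ and $f\leq\one_{S'}+Q_Zf$. Since $\|Q_Z\|\leq1/2$, iterating this inequality yields
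\[
f\leq\sum_{i\geq0}Q_Z^i\one_{S'}.
\]
The $i$-th term vanishes at $v$ if $i<n$, and it is at most $2^{-i}|S'|^{1/2}$ in any case.
\end{proof}

\section{Steering a geodesic}\label{sec:steering}

Let $\gamma:\R\to X$ be a unit speed geodesic with lift $\wt\gamma$ to $\HH$. We call $\gamma$ \emph{$L$-isolated} if
\[
d\big(\wt\gamma(t),h\wt\gamma(t')\big)\geq2
\]
for all $|t|\leq L$, all $t'\in\R$ and all deck transformations $h\neq1$. In words, the arc $\gamma([-L,L])$ is embedded and the geodesic never comes back near it. Such a geodesic is not closed, so all its self-intersections are transverse.

\begin{prop}\label{prop:steering}
There are constants $s=s(\lambda)$ and $c=c(\lambda,\eps)>0$ such that the following holds if $\sys(X)\geq s$ and the genus $g$ of $X$ is large. For every $x\in X$ there is a $cg$-isolated geodesic $\gamma$ with $\gamma(0)=x$ such that each of the rays $\gamma|_{[0,\infty)}$ and $\gamma|_{(-\infty,0]}$ intersects itself.
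\end{prop}

\begin{proof}
A disk of radius $T+5$ contains at most $\beta=A(T+6)/A(1/2)$ points of $\calN$. Choose an integer $n\geq1$ with $2^{1-n}(2\beta)^{1/2}\leq1/4$, then an integer $m\geq2$ with
\[
(m-1)T-10\geq n(T+3),
\]
and set $s=10mT$. These numbers depend only on $\lambda$. Let $N$ be the largest integer such that $5(2N+1)\beta\leq\sigma$. Then $NT\geq cg$ for large $g$, with $c=c(\lambda,\eps)>0$.

\smallskip\noindent\emph{The nested intervals.}
Let $\gamma_\theta$ be the geodesic that leaves $x$ at angle $\theta$. We will choose angles $\theta_0,\theta_1,\ldots$ such that the intervals
\[
I_k=[\theta_k-e^{-kT},\theta_k+e^{-kT}]
\]
are nested. Write $y_{\pm k}=\gamma_{\theta_k}(\pm kT)$ and let $v_{\pm k}$ be a point of $\calN$ nearest to $y_{\pm k}$. Since $e^{-kT}\sinh(kT)\leq1/2$, every $\theta\in I_k$ satisfies
\begin{equation}\label{eq:shadow}
d(\gamma_\theta(jT),y_j)\leq\tfrac12\quad\text{and}\quad d(\gamma_\theta(jT),v_j)\leq\tfrac32\qquad\text{for }|j|\leq k.
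\end{equation}
The obstacles are the places already visited, recorded with a delay of $m$ steps:
\[
S_k=\big\{v\in\calN: d(v,v_j)\leq T+5\text{ for some }|j|\leq\min(k-m,N)\big\}.
\]
Note that $5|S_k|\leq\sigma$. We will arrange that for all $k\geq m$,
\begin{enumerate}[(a)]
\item $d(y_k,y_{-k})\geq2mT$;
\item $u_{S_k}(v_{k})\leq\frac12$ and $u_{S_k}(v_{-k})\leq\frac12$.
\end{enumerate}

Observe that (a) and \eqref{eq:shadow} imply
\begin{equation}\label{eq:apart}
d(v_{\pm k},v_{\mp j})\geq(2mT-2)-(mT+3)=mT-5\qquad\text{for }k-m\leq j\leq k.
\end{equation}
Also $d(v_{\pm k},v_{\pm(k-m)})\geq mT-3$, because geodesic arcs of length at most $s/2$ are minimizing. So the points of $S_k\setminus S_{k-1}$, of which there are at most $2\beta$, lie at distance at least $(m-1)T-10$ from $v_k$ and $v_{-k}$. By Lemma~\ref{lem:potential}(iii), condition (b) follows from (a) together with
\begin{enumerate}
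\item[(b$'$)] $u_{S_{k-1}}(v_{k})\leq\frac14$ and $u_{S_{k-1}}(v_{-k})\leq\frac14$.
\end{enumerate}
To begin, let $\theta_0=\cdots=\theta_m$ be arbitrary. Then (a) and (b$'$) hold for $k=m$, as $S_{m-1}$ is empty.

\smallskip\noindent\emph{One step.}
Suppose that (a) and (b) hold at stage $k$. Choose $\theta_{k+1}$ uniformly at random in the middle half of $I_k$, so that $I_{k+1}\subset I_k$. Each of the two points $\wt\gamma_{\theta_{k+1}}(\pm(k+1)T)$ is uniformly distributed on a circular arc of length $e^{-kT}\sinh((k+1)T)\geq e^T/3$. A circle meets a convex set in arcs whose total length is at most the perimeter of the set. Therefore,
\begin{equation}\label{eq:convex}
\text{each point lies in a given convex set of perimeter $\ell$ with probability $\leq3\ell e^{-T}$.}
\end{equation}

We have $v_{k+1}=w$ only if $d(v_k,w)\leq T+3$ and the forward point lies in the unit disk around a lift of $w$. Only one lift is within reach, by the bound on the systole. So the probability that $v_{k+1}=w$ is at most $25e^{-T}$ for such $w$, that is, at most $Q(v_k,w)/40$. By Lemma~\ref{lem:potential}(ii) and (b), the expectation of $u_{S_k}(v_{k+1})$ is at most
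\[
\tfrac1{40}(Qu_{S_k})(v_k)\leq\tfrac1{40}.
\]
Thus $u_{S_k}(v_{k+1})>1/4$ with probability at most $1/10$, and likewise for $v_{-k-1}$.

We turn to (a). Let $D=d(y_k,y_{-k})$. Each end moves by at most $T+\frac12$, so we may assume that $D\leq2mT+2T+1$. Take lifts $y$ and $y'$ of $y_k$ and $y_{-k}$ at distance $D$, and let $q$ and $q'$ be the lifts of $y_{k+1}$ and $y_{-k-1}$ obtained by continuing from them. Since $d(q,q')\leq s/2$, we have $d(q,q')=d(y_{k+1},y_{-k-1})$.

Let $z$ be the midpoint between $y$ and $y'$. As $D/2\geq2T$, the angles $\angle yzq$ and $\angle y'zq'$ are at most $\pi/4$. Hence $\angle qzq'\geq\pi/2$ and
\[
d(q,q')\geq d(q,z)+d(q',z)-2 .
\]
If $\phi=\angle zyq$, the law of cosines gives
\[
\cosh d(q,z)\geq\sinh(T-\tfrac12)\sinh(D/2)(1-\cos\phi).
\]
So $d(q,z)<D/2+1$ forces $\phi\leq Ce^{-T/2}$. In that case $q$ lies in a fixed convex sector at $y$ of radius $T+1$ and perimeter at most $Ce^{T/2}$. By \eqref{eq:convex}, this has probability at most $1/10$ if $T$ is large. The same holds for $q'$, and outside these two events we have $d(q,q')\geq D\geq2mT$.

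Altogether, (a) and (b$'$) hold at stage $k+1$ with probability at least $3/5$. The construction can thus be continued forever.

\smallskip\noindent\emph{The limit is isolated.}
Let $\theta$ be the common point of the intervals $I_k$ and let $\gamma=\gamma_\theta$. Suppose that $d(\wt\gamma(t),h\wt\gamma(t'))<2$ with $|t|\leq NT$ and $h\neq1$. Let $j$ and $k$ be integers nearest to $t/T$ and $t'/T$. Then $d(v_j,v_k)<T+5$ by \eqref{eq:shadow}. Exchanging $j$ and $k$ if necessary, we may assume that $|j|\leq\min(|k|,N)$.

If $|j-k|\leq2m$, then $h$ moves a point by less than $(2m+1)T+2<s$, which is impossible. So $|j-k|>2m$ and $|k|>m$. If $|j|\leq|k|-m$, then $v_k\in S_{|k|}$, contrary to (b) and Lemma~\ref{lem:potential}(i). In the remaining case $j$ and $k$ have opposite signs, and \eqref{eq:apart} gives $d(v_j,v_k)\geq mT-5>T+5$. This is again a contradiction, so $\gamma$ is $NT$-isolated.

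\smallskip\noindent\emph{Both rays can be made to intersect themselves.}
At each stage $k\geq m$ there are two admissible values of $\theta_{k+1}$ at distance at least $e^{-kT}/2$. The two resulting intervals $I_{k+1}$ are at distance at least $e^{-kT}/4$. For every $i$, we can therefore find $2^i$ limit angles at pairwise distance more than $e^{-(m+i)T}$. By Corollary~\ref{cor:rays} below, the number of these for which one of the two rays is simple is bounded by a polynomial in $i$. For large $i$, some limit angle is left over.
\end{proof}

\section{Closing up}\label{sec:closing}

Approximating a long simple arc by a simple geodesic is the subject of \cite{BPfinding}. For isolated geodesics there is a short direct argument.

\begin{prop}\label{prop:closing}
Let $\gamma$ be an $L$-isolated geodesic, with $L>0$, such that each of its two rays intersects itself. Then some simple closed geodesic passes within distance $1/\sinh L$ of $\gamma(0)$.
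\end{prop}

\begin{proof}
No self-intersection of $\gamma$ involves a time in $[-L,L]$. Let $a_2$ be the first positive time such that $\gamma(a_2)=\gamma(a_1)$ for some $a_1\in[0,a_2)$. Let $b_2$ be the first positive time such that $\gamma(-b_2)=\gamma(t)$ for some $t\in(-b_2,a_2)$. Then $\gamma$ is injective on $(-b_2,a_2)$, and $a_1$, $b_2$ and $|t|$ all exceed $L$.

If $t>0$, let $\omega$ be the simple loop $\gamma|_{[-b_2,t]}$. If $t=-b_1<0$, then $\gamma|_{[a_1,a_2]}$ and $\gamma|_{[-b_2,-b_1]}$ are disjoint simple loops joined by an embedded arc. A regular neighborhood of this graph is a pair of pants, one of whose boundary components follows the arc twice and each loop once. Up to orientation, that component is homotopic to
\[
\gamma|_{[-b_1,a_2]}\cdot\big(\gamma|_{[-b_2,a_1]}\big)^{-1}\qquad\text{or}\qquad\gamma|_{[-b_2,a_2]}\cdot\big(\gamma|_{[-b_1,a_1]}\big)^{-1},
\]
and we let $\omega$ be that concatenation. In all cases, $\omega$ is homotopic to a simple closed curve. It consists of one or two segments of $\gamma$ that contain $\gamma([-L,L])$, and its corners are at transverse self-intersections of $\gamma$.

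Lift $\omega$ to a bi-infinite path made of segments $J_i$. Each $J_i$ contains a lift $J_i'$ of $\gamma([-L,L])$, and $J_i'$ is at distance at least $2$ from the lines carrying $J_{i-1}$ and $J_{i+1}$. Draw the perpendiculars to $J_i'$ at its endpoints. Let $H_i^-$ and $H_i^+$ be the disjoint closed half-planes that they bound behind and ahead of $J_i'$.

Let $o$ be the corner between $J_i$ and $J_{i+1}$, let $\phi\in(0,\pi)$ be its angle, and let $r=d(o,J_i')$. Then $\sinh r\sin\phi\geq\sinh2$. Seen from $o$, the complement of $H_i^+$ lies within an angle $\alpha$ of $J_i$, where
\[
\alpha\leq\tan\alpha=\frac1{\sinh r}\leq\frac{\sin\phi}{\sinh2}<\frac\phi2 .
\]
Similarly, the complement of $H_{i+1}^-$ lies within an angle less than $\phi/2$ of $J_{i+1}$. These two complements are therefore disjoint. It follows that $H_{i+1}^+\subset H_i^+$ and $H_i^-\subset H_{i+1}^-$, with boundaries at distance at least $2L$.

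The deck transformation that shifts the path is thus non-trivial, and its axis has one endpoint in each of the half-planes $H_0^\pm$. Seen from the midpoint of $J_0'$, these endpoints are within an angle $\arctan(1/\sinh L)$ of the two directions of $J_0'$. So the axis passes within distance $\arcsinh(1/\sinh L)\leq 1/\sinh L$ of that midpoint. It projects to the closed geodesic homotopic to $\omega$, which is simple.
\end{proof}

Theorem~\ref{thm:criterion} follows from Propositions~\ref{prop:steering} and~\ref{prop:closing}, after decreasing $c$.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $\lambda$ be the absolute constant of Proposition~\ref{prop:expanding}, and let $s$ be given by Theorem~\ref{thm:criterion} for this $\lambda$. Fix a power of two $p\geq\max(8,2s)$. This determines $M$, $G_0$, $\eta$ and $\eps$. For every large $g$, the surface of Section~\ref{sec:gluing} has genus $g$, has systole at least $s$ and is $(\lambda,\eps)$-expanding. Theorem~\ref{thm:criterion} applies to it.
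\end{proof}

\section{Gaps}\label{sec:gaps}

Now let $X$ be any closed hyperbolic surface of genus $g$. Let $c_1,c_2,\ldots$ be its primitive closed geodesics of length $\ell_i\leq2\arcsinh1$. By the collar theorem \cite[Theorems 4.1.1 and 4.1.6]{Buser}, they are simple, there are at most $3g-3$ of them, and they have disjoint embedded collars of half-width $w_i$, where $\sinh w_i\sinh(\ell_i/2)=1$. Outside the collars, the injectivity radius is at least $\arcsinh1$. Set
\[
W=g+\sum_i(1+w_i)^2 .
\]
We will show that $\gap(X)\geq e^{-CW}$, and then that either $W\leq Cg$ or $X$ has a much larger gap.

\subsection*{Counting simple arcs}
We follow the coding of Birman and Series \cite{BirmanSeries}, keeping track of its dependence on the surface.

\begin{lem}\label{lem:triangulation}
The surface $X$ has a geodesic triangulation with at most $CW$ edges, all of length at most $1/5$, such that any unit disk meets at most $C$ edges. Moreover, there are integers $m_e\geq1$ with $\sum_e\log m_e\leq CW$ such that a transverse geodesic arc of length at most $1$ crosses the edge $e$ at most $m_e$ times.
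\end{lem}

\begin{proof}
Let $\calV\subset X$ be a maximal set of points at pairwise distance at least $1/10$. At most $Cg$ of them lie outside the collars, by area. At most $C(1+w_i)$ lie in the $i$-th collar, which is a cylinder of height $2w_i$ and bounded circumference. Take the Delaunay decomposition of $\HH$ for the preimage of $\calV$ and subdivide its cells equivariantly into triangles. The quotient triangulation has $3|\calV|+6g-6$ edges, all of length at most $1/5$. Loops and multiple edges are allowed.

A disk of radius $2$ contains at most $C$ points of $\calV$. The disk of radius $1/4$ around a vertex $v$ is either embedded or contained in a collar. Distinct geodesic arcs are not homotopic relative to their endpoints. So in either case there are at most two edges from $v$ to any other vertex, and at most one loop at $v$. This bounds the valence, and hence the number of edges meeting a unit disk.

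If $v$ is an endpoint of $e$ and $\rho$ is the injectivity radius at $v$, then at most $C\max(1,\rho^{-2})$ lifts of $e$ meet a unit disk in $\HH$. In the $i$-th collar we have $\rho\geq\ell_i/2\geq e^{-w_i}/2$. So we can take $\log m_e\leq C(1+w_i)$ for the at most $C(1+w_i)$ edges with an endpoint in that collar, and $m_e\leq C$ for the others.
\end{proof}

Call a geodesic arc \emph{generic} if it is embedded and avoids the vertices. Two generic arcs have the same \emph{type} if they have lifts that cross the same sequence of lifted edges. Every compact arc on a simple geodesic or a simple ray is a limit of generic arcs. Indeed, being embedded is an open condition, and an arc that wraps around a simple closed geodesic is a limit of embedded arcs that spiral towards it.

\begin{lem}\label{lem:types}
For $\ell\geq1$, there are at most $(2+\ell/W)^{CW}$ types of generic arcs of length $\ell$.
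\end{lem}

\begin{proof}
Trim the arc so that it starts and ends on edges, and let $n_e$ be the number of its points on the edge $e$. Record the numbers $n_e$, which of these points are the initial and terminal ones, and on which side of the edge the arc lies at each of those two points. Within a triangle, the arc consists of disjoint chords joining different sides, and there is at most one way to draw such chords with given endpoints. Hence these data determine the type.

Cut the arc into $\lceil\ell\rceil$ pieces of length at most $1$, and let $k_e$ be the number of pieces that meet $e$. Then $\sum_ek_e\leq C\ell$ and $n_e\leq m_ek_e$. Divide each $n_e$ by $m_e$ with remainder. If there are $E$ edges, this shows that there are at most
\[
\binom{\lceil C\ell\rceil+E}{E}\prod_em_e
\]
possibilities for the vector $(n_e)$. There are at most $(C\ell\max_em_e)^2$ possibilities for the remaining data. The result follows from Lemma~\ref{lem:triangulation} and the bound $\binom{a+b}{b}\leq(e(1+a/b))^b$, applied with $b=\lceil CW\rceil\geq E$.
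\end{proof}

\begin{cor}\label{cor:rays}
Fix $X$ and $x\in X$. For $\ell\geq 1$, the set of directions at $x$ whose ray is simple can be covered by intervals of length $e^{-\ell}$ whose number is bounded by a polynomial in $\ell$.
\end{cor}

\begin{proof}
Lift the rays to start at a fixed point of $\HH$, and approximate their initial arcs of length $\ell$ by generic arcs. There are finitely many choices for the first lifted edge crossed. That edge and the type determine the last lifted edge, hence the endpoint up to distance $1$, hence the direction up to $Ce^{-\ell}$.
\end{proof}

\begin{cor}\label{cor:W}
We have $\gap(X)\geq e^{-CW}$.
\end{cor}

\begin{proof}
Two generic arcs of length $2L$ and of the same type have lifts whose corresponding endpoints are within distance $1$. The midpoint of one lift is then within distance $1$ of the midpoint of the other, and within distance $Ce^{-L}$ of the other lift. So for each type, the closed $e^{-L}$-neighborhood of the set of midpoints has area at most $Ce^{-L}$. Every point of $\BS(X)$ is a limit of such midpoints. Taking $L=KW$, we find that the $e^{-L}$-neighborhood of $\BS(X)$ has area at most
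\[
Ce^{-KW}(2+2K)^{CW}.
\]
This is less than $\area(X)$ if $K$ is a large enough absolute constant.
\end{proof}

\subsection*{Wide collars}
Two wide collars that are close to each other create a gap, much as cusps do in McShane's work \cite{McShane}.

\begin{lem}\label{lem:collars}
Suppose that two distinct lifts of collars, of half-widths $w$ and $w'$, are at distance $D$ in $\HH$, and that $\min(w,w')\geq D+6$. Then $\gap(X)\geq e^{-D}/50$.
\end{lem}

\begin{proof}
We first recall why a lift of a simple geodesic that enters an open lifted collar is at distance zero from its core. If it were at distance $r\in(0,w_i)$ from a lift of $c_i$, then its orthogonal projection to that lift would have length $2\arcsinh(1/\sinh r)>\ell_i$. It would therefore cross its own translate.

In the upper half-plane, we may assume that the two cores are the semicircles $|z|=e^{w}$ and $|z|=e^{-D-w'}$. The distance $r$ from a point $z$ to the semicircle of radius $R$ centered at $0$ satisfies
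\begin{equation}\label{eq:distance}
\sinh r=\frac{\big||z|^2-R^2\big|}{2R\operatorname{Im}z}.
\end{equation}
Let $\delta=e^{-D}/10$. Suppose that a lift $\wt\gamma$ of a simple geodesic passes through a point $z$ of the box
\[
\delta/2\leq\operatorname{Re}z\leq3\delta/2,\qquad1.9\leq\operatorname{Im}z\leq2.1 .
\]
By \eqref{eq:distance}, this point is inside the first collar. So $\wt\gamma$ has an endpoint $b$ with $|b|\geq e^w$, possibly $b=\infty$. Its other endpoint $a$ satisfies
\[
|a-\operatorname{Re}z|=\frac{(\operatorname{Im}z)^2}{|b-\operatorname{Re}z|}\leq5e^{-w}\leq\frac\delta4 .
\]
Thus $\delta/4\leq a\leq2\delta$. Since $e^{-D-w'}<\delta/4$, the line $\wt\gamma$ is at positive distance from the second core.

On the other hand, on its way from $z$ to $a$ it passes through a point with imaginary part $e^{-D}/2$ and real part in $[0,2\delta]$. At that point, \eqref{eq:distance} gives $\sinh r\leq0.29\,e^{w'}<\sinh w'$ for the distance $r$ to the second core. So $\wt\gamma$ enters the second collar, which is a contradiction. No lift of a simple geodesic meets the box, and the box contains the hyperbolic disk of radius $\delta/5$ around $\delta+2i$.
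\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For $w\geq6$, let $N(w)$ be the number of collars of half-width at least $w$. If $N(w)\geq1$, let $D(w)$ be the smallest distance between two distinct lifts of these collars. They remain embedded and disjoint when each is widened by $D(w)/2$ on both sides. The area of a widened collar is
\[
2\ell_i\sinh\big(w_i+D(w)/2\big)\geq\frac{2\ell_i}{\sinh(\ell_i/2)}\,e^{D(w)/2}\geq3e^{D(w)/2}.
\]
Comparing with the area of $X$, we obtain
\[
N(w)\,e^{D(w)/2}\leq5g .
\]

If $D(w)\leq w-6$ for some $w$, then Lemma~\ref{lem:collars} gives $\gap(X)\geq1/(1250g^2)$, which is more than we need. Otherwise, $N(w)\leq5g\,e^{3-w/2}$ for all $w\geq6$. There are at most $3g-3$ collars in total, so $\sum_i(1+w_i)^2\leq Cg$. Hence $W\leq Cg$, and Corollary~\ref{cor:W} completes the proof.
\end{proof}

\subsection*{Questions}
We have not tried to optimize the constants in Theorems~\ref{thm:dense} and~\ref{thm:gap}, and the ones given by our proofs are far apart.

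\begin{question}
Does $\frac1g\log(1/r_g)$ converge as $g\to\infty$?
\end{question}

Theorem~\ref{thm:criterion} does not allow any short closed geodesic, although a few well separated ones ought to be harmless.

\begin{question}
Is there a $c>0$ such that a Weil--Petersson random surface $X$ of genus $g$ satisfies $\gap(X)\leq e^{-cg}$ with probability tending to one?
\end{question}

\begin{thebibliography}{KSV07}

\bibitem[AP90]{ArchPerkel}
D.~Archdeacon and M.~Perkel, \emph{Constructing polygonal graphs of large girth and degree}, Congr. Numer. \textbf{70} (1990), 81--85.

\bibitem[BS85]{BirmanSeries}
J.~S. Birman and C.~Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology \textbf{24} (1985), 217--225.

\bibitem[Bus10]{Buser}
P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Modern Birkh\"auser Classics, Birkh\"auser, Boston, 2010.

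\bibitem[BP18]{BPsparse}
P.~Buser and H.~Parlier, \emph{Quantifying the sparseness of simple geodesics on hyperbolic surfaces}, preprint, 2018.

\bibitem[BP26]{BPfinding}
P.~Buser and H.~Parlier, \emph{Finding the Birman--Series set}, preprint, 2026, arXiv:2610.13645.

\bibitem[BS94]{BuserSarnak}
P.~Buser and P.~Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. \textbf{117} (1994), 27--56.

\bibitem[Eva79]{Evans}
C.~W. Evans, \emph{Net structure and cages}, Discrete Math. \textbf{27} (1979), 193--204.

\bibitem[FB19]{FB}
M.~Fortier Bourque, \emph{Hyperbolic surfaces with sublinearly many systoles that fill}, 2019, arXiv:1904.01945.

\bibitem[FP87]{FP}
J.~Friedman and N.~Pippenger, \emph{Expanding graphs contain all small trees}, Combinatorica \textbf{7} (1987), 71--76.

\bibitem[KSV07]{KSV}
M.~G. Katz, M.~Schaps, and U.~Vishne, \emph{Logarithmic growth of systole of arithmetic Riemann surfaces along congruence subgroups}, J. Differential Geom. \textbf{76} (2007), 399--422.

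\bibitem[McS98]{McShane}
G.~McShane, \emph{Simple geodesics and a series constant over Teichm\"uller space}, Invent. Math. \textbf{132} (1998), 607--632.

\bibitem[Sch66]{Schmidt}
W.~M. Schmidt, \emph{On badly approximable numbers and certain games}, Trans. Amer. Math. Soc. \textbf{123} (1966), 178--199.

\bibitem[SS11]{SeressSwartz}
\'A.~Seress and E.~Swartz, \emph{A note on the girth-doubling construction for polygonal graphs}, J. Graph Theory \textbf{68} (2011).

\end{thebibliography}

\end{document}
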